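\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sV}{\mathsf V}
\newcommand{\RW}{\mathsf{RW}}
\newcommand{\Fam}{\mathsf{Fam}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dR}{\mathrm{dR}}
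\newcommand{\iso}{\mathrm{iso}}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\newcommand{\Int}{{\textstyle\int}}

\begin{document}

\title[Canonical transformations of $A_\infty$-families]{Canonical transformations of $A_\infty$-families and the Rozansky--Witten 2-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inner deformations of a family of $A_\infty$-algebras, defined by cup products of its derivatives, obey a Hamilton--Jacobi equation. Starting from this observation, we construct a homotopy coherent action of the group of canonical transformations on families of 2-periodic dg categories. We use it to build, on every holomorphic symplectic manifold, a sheaf of 2-categories of the form predicted by Kapustin, Rozansky and Saulina. Its objects live on Lagrangian submanifolds, its 1-morphisms are locally matrix factorizations, and composition is the tensor product. Curves on a K3 surface serve as an example.
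\end{abstract}

\maketitle

\section{Introduction}

A family of $A_\infty$-structures $m(t)$ can be deformed with no further input. Its derivatives $\partial m/\partial t_i$ are Hochschild cocycles, and every cup polynomial in them generates a flow on the space of families. These \emph{inner deformations} were introduced by Sharapov and Skvortsov \cite{SS,SS2}, who were motivated by higher-spin gravity and who asked what Lie algebra the flows generate. The equation of a flow has the form $\partial m/\partial s=H(t,\partial m/\partial t)$, that is, it is a Hamilton--Jacobi equation. This suggests that a family of categories over a manifold $Y$ is really an object on $T^*Y$, that canonical transformations act on such objects, and that the objects can be glued over an arbitrary symplectic manifold.

Physics leads to the same expectation. Kapustin, Rozansky and Saulina \cite{KRS,KR} predicted that the boundary conditions of the Rozansky--Witten model with holomorphic symplectic target $X$ form a 2-category. Its basic objects are Lagrangian submanifolds. For $X=T^*Y$, the morphisms between the graphs of $dW$ and $dW'$ are the matrix factorizations of $W'-W$. Rigorous models exist for vector spaces and cotangent bundles; see \cite{KR,BCR,St} and also \cite{Y}. Deformed cotangent bundles were treated in \cite{KR} in low orders of perturbation theory. For general $X$, the closest result known to us is that of Hennion, Holstein and Robalo \cite{HHR}. Given orientation data, they glue the matrix factorization categories of a single Lagrangian intersection, up to isotopy of functors.

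Here we construct the 2-category for every $X$. Put $\Lambda=\C[u,u^{-1}]$ with $|u|=2$. By a \emph{periodic 2-category} we mean an $\infty$-category enriched in presentable $\Lambda$-linear dg categories. For a holomorphic function $f$ on $Y$, let $\MF(Y,f)$ be the sheaf, on the critical set, of cocomplete categories of matrix factorizations of $f$ minus its locally constant critical value (Sec.~2.3).

An \emph{orientation} of $X$ is a null-homotopy of the map $X\to K(\Z/2,4)$ given by $c_2(TX)$ mod $2$. On a Lagrangian $L$ one has $c_2(TX)|_L=2c_2(L)-c_1(L)^2$, so a square root of the canonical bundle $K_L$ gives such a null-homotopy along $L$. We call $L$ \emph{spin} if the square root can be chosen so that the two null-homotopies agree up to homotopy. The agreement is automatic when $H^3(L,\Z/2)=0$. Our main result is the following.

\begin{theorem}\label{main}
Every holomorphic symplectic manifold $X$ carries a sheaf $\RW_X$ of periodic 2-categories, natural under open symplectic embeddings, with the following properties.
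\begin{enumerate}
\item Each object, or \emph{brane}, is supported on a closed Lagrangian submanifold. Locally, each Lagrangian submanifold supports a brane, unique up to equivalence.
\item Given finitely many branes $\cL_i$ through a point, there is a Darboux neighborhood $O\subset T^*Y$ in which their supports are the graphs of differentials $dW_i$, and
$$
\sHom(\cL_i,\cL_j)\simeq\MF(Y,W_j-W_i)\,,
$$
with composition given by the tensor product. The 1-morphisms that are locally summands of factorizations of finite rank form a sub-2-category, independent of the charts.
\item If $L$ supports a brane, then $c_1(L)$ is even.
\end{enumerate}
For oriented $X$ there is a sheaf $\RW^0_X$, natural under oriented embeddings, that has these properties and two more.
\begin{enumerate}\setcounter{enumi}{3}
\item If $X=T^*Y$ is oriented by a square root of $K_Y$, then every function on $Y$ defines a brane, and \textup{(2)} holds for these branes globally.
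\item A closed spin Lagrangian $L$ supports a global brane if the inclusion $TL\subset TX|_L$ splits holomorphically, or if $H^j(L,\cO_L)=0$ for all odd $j\geq 9$. In particular, it always does if $\dim_\C X\leq16$.
\end{enumerate}
\end{theorem}

The manifold need not be compact, algebraic or exact. Part (2) gives, for a single brane, a sheaf of monoidal categories that is locally the 2-periodic derived category of $L$, as predicted in \cite{KRS,KR}. Part (5) falls short of the full prediction: in dimensions above $16$ we do not prove that every spin Lagrangian supports a brane. We make no claim about the center of $\RW_X$ or about the associated field theory.

The heart of the proof is Theorem \ref{weil}, which makes the group of canonical transformations act coherently on families of categories. Its kernels are matrix factorizations of generating functions, an idea taken from \cite{KR} and modeled on Fourier integral operators \cite{Ho}. They compose correctly up to local equivalence, and there is an infinite sequence of obstructions to making the equivalences coherent. We show that all of them vanish, the first two for topological reasons and the rest by counting weights.

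The plan is a categorical analog of the quantization of contact and symplectic manifolds and their Lagrangians \cite{Ka,PS,DS}. The obstruction theory parallels that for Brauer--Picard groups of fusion categories \cite{ENO}, and the weight count is familiar from formal geometry \cite{Ko,BK}. Matrix factorizations were treated as categories over the de Rham space in \cite{HHR}. The class $c_2$ mod $2$ is a known anomaly of three-dimensional theories \cite{BDFRT}.

Sec.~2 relates inner deformations to curvature and sets up the categories we use. Sec.~3 constructs the action of canonical transformations. In Sec.~4 we globalize it, prove Theorem \ref{main}, and work out an example.

\section{Families and curvature}

All linear categories are presentable stable $\infty$-categories, functors between them preserve colimits, and their tensor products are those of \cite{HA}. Sheaves and groups are understood in the homotopical sense. We write $t=(t_1,\ldots,t_n)$, and similarly for other groups of variables.

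\subsection{Inner deformations}
Let $m(t)$ be a family of strictly unital, possibly curved, $A_\infty$-structures over $\Lambda$, and put $m_{(i)}=\partial m/\partial t_i$. A polynomial $H(t,p)$ defines the inner deformation \cite{SS}
\begin{equation}\label{flow}
\frac{\partial m}{\partial s}=u\,H\big(t,u^{-1}m_{(1)},\ldots,u^{-1}m_{(n)}\big)\,,
\end{equation}
where the products on the right are cup products.

\begin{proposition}\label{HJ}
Let $S(s,t,v)$ be the formal solution of $\partial_sS=H(t,\partial_tS)$ with $S|_{s=0}=v\cdot t$. Adjoin central variables $t',v$ to the algebra and put
$$
\tilde m=m(t')+u\big(S(s,t,v)-v\cdot t'\big)\mathbf 1\,.
$$
Then $\tilde m$ is a family of curved $A_\infty$-structures with parameters $(s,t)$, and it satisfies \eqref{flow}.
\end{proposition}

\begin{proof}
Adding a multiple of a strict unit to the curvature preserves the Stasheff identities. We have $\tilde m_{(i)}=u\,\partial_{t_i}S\,\mathbf 1$ and $\partial_s\tilde m=u\,\partial_sS\,\mathbf 1$. The cup product of multiples of the unit is their ordinary product, so \eqref{flow} reduces to the equation for $S$.
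\end{proof}

Thus the flow is realized by adding, as curvature, a generating function of the Hamiltonian flow of $H$. At $s=0$ this function is $v\cdot(t-t')$, which we shall see is the identity kernel. We now define such kernels for categories of modules.

\subsection{Germs}
\begin{definition}
A \emph{germ} $\sT=(T,Z)$ is a complex manifold $T$ with a closed analytic subset $Z$. A morphism $(T,Z)\to(T',Z')$ is a germ along $Z$ of a holomorphic map taking $Z$ into $Z'$. Coverings are open coverings of $Z$. We put $\cO=\cO_T|_Z$ and $\hO=\varprojlim\cO/I_Z^r$. Finally, $J(\sT)\subset\cO(\sT)$ is the additive group of functions $W$ such that $W$ and $dW$ vanish at every point of $Z$.
\end{definition}

A manifold $Y$ is identified with $(Y,Y)$, and $\sD^n=(\C^n,0)$. For an analytic space $N$ we define the sheaf $N_\dR(T,Z)=\mathrm{Hol}(Z,N)$, with $Z$ reduced. By Cartan's Theorem B, $\hO$ has no higher cohomology when $Z$ is Stein. Since each $Z$ is finite-dimensional, Postnikov towers of sheaves converge.

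Let $\cV(\sT)$ be the derived category of sheaves of dg $\cO[u^{\pm1}]$-modules on $Z$ whose cohomology stalks are $I_Z$-power torsion. The projection $\Gamma_Z$ onto torsion modules is locally the tensor product with $\bigotimes_i(\cO\to\cO[f_i^{-1}])$, where the $f_i$ generate $I_Z$. It makes $\cV(\sT)$ symmetric monoidal, and pullback followed by $\Gamma_Z$ makes it functorial in $\sT$. Completion identifies torsion modules with derived complete modules, and takes the unit to $\hO[u^{\pm1}]$. We use three formal properties.
\begin{enumerate}
\item[(V1)] The $\infty$-categories $\Mod_{\cV(\sT)}$ of $\cV(\sT)$-linear categories form a sheaf.
\item[(V2)] For a closed analytic subset $Z'\subset Z$, restriction of scalars embeds $\Mod_{\cV(T,Z')}$ fully faithfully in $\Mod_{\cV(T,Z)}$, compatibly with base change. We call this \emph{extension by zero}.
\item[(V3)] $\cV(\sT\times\sD^n)\simeq\cV(\sT)\otimes_\Lambda\cV(\sD^n)$.
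\end{enumerate}
For (V1), restriction to an open set $j$ is given by the idempotent object $j_!j^*1$, and the unit is the colimit of these objects over the nerve of a covering. For (V2), use the idempotent object $\Gamma_{Z'}1$. Property (V3) holds because $\cO_\sT[t]\to\cO_{\sT\times\sD^n}$ induces a quasi-isomorphism on the Koszul complex of $t$.

\begin{proposition}\label{pic}
An invertible object of $\cV(\sT)$ is locally equivalent to $1$ or $1[1]$.
\end{proposition}

\begin{proof}
We use complete modules, and put $M_r=M\otimes\cO/I_Z^r$. If an invertible module is trivial modulo an ideal $\mathfrak a$, then its tensor product with $\mathfrak a^r/\mathfrak a^{r+1}$ is $(\mathfrak a^r/\mathfrak a^{r+1})[u^{\pm1}]$. This has no odd cohomology, so a generator lifts to all orders.

Apply this first to the stalk of $M_1$ at $z$ and the maximal ideal of $\cO_{Z,z}$. The stalk is invertible, hence perfect, and after a shift it is trivial over the residue field. It therefore becomes trivial over the completed local ring. By faithful flatness its cohomology is free of rank one. A generator extends to a map $\cO_Z[u^{\pm1}]\to M_1$ near $z$. The cone is dualizable with zero stalk, so it vanishes near $z$. Now apply the same argument to $\mathfrak a=I_Z$ on a Stein neighborhood. It trivializes $M=\varprojlim M_r$.
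\end{proof}

\subsection{The exponential of a curvature}
A \emph{factorization} of $W\in\cO(\sT)$ is a free graded $\cO[u^{\pm1}]$-module $E$ of finite rank with an operator $\delta$ of degree one such that $\delta^2=uW$. The sheaves $\sHom(E,E')$ are complexes. They compute derived tensor products, since the stalks of $\cO$ have finite global dimension. We call $E$ \emph{full} if the fiber of $\sEnd E$ at every point of $Z$ has nonzero cohomology. Fullness is preserved by pullbacks, duals and tensor products. The next statement is a form of the Thom--Sebastiani theorem \cite{Pr}.

\begin{proposition}\label{exp}
There is a map of sheaves of $E_\infty$-groups $W\mapsto e^W$ from $J$ to invertible $\cV$-linear categories, such that $e^W$ is the category of $\sEnd E$-modules in $\cV(\sT)$ for every full factorization $E$ of $W$.
\end{proposition}

\begin{proof}
Full factorizations exist locally. This is clear if $W=0$. Otherwise let $R=\cO_{T,z}$, and let $E$ correspond to a high syzygy of $R/I_Z$ over $R/(W)$ \cite{Ei}. At a minimal prime of $I_Z$ the ring $R/(W)$ is singular, since $W\in J$, and $R/I_Z$ localizes to its residue field. So the syzygy is not free there. Hence the support of the cohomology of $\sEnd E$ contains $Z$ near $z$.

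Let $E$ be full and $A=\sEnd E$. A nonzero torsion complex over $R$ has nonzero fiber at some prime containing $I_Z$ \cite{Ne}, and $A$ has nonzero fiber at all such primes. Thus $A\otimes-$ is conservative on $\cV(\sT)$. For any two factorizations $E',E''$ of $W$, consider
$$
\sHom(E,E')\otimes_A\sHom(E'',E)\longrightarrow\sHom(E'',E')\,.
$$
Tensoring with $A=E^\vee\otimes E$ replaces $E'$ by the product of $E$ and the complex $E'\otimes E^\vee$, and then the map is clearly an equivalence. So it is an equivalence in $\cV(\sT)$.

If $W$ has a full factorization, define $e^W$ as the category of $\cV(\sT)$-enriched presheaves \cite{Hi} on the category of all factorizations of $W$. By what we have just proved, it is the category of $A$-modules. Pullback and tensor product of factorizations make $e^W$ functorial in $\sT$ and lax symmetric monoidal in $W$. The comparison functors are equivalences, because $\sEnd$ commutes with pullback and $\sEnd(E\otimes E')=\sEnd E\otimes\sEnd E'$. Also $e^0=\cV(\sT)$. Such $W$ form a presheaf of groups with sheafification $J$, and (V1) finishes the proof.
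\end{proof}

If $f$ has critical set $N\subset Y$, let $c$ be the locally constant function near $N$ that equals $f$ on $N$. We define $\MF(Y,f)$ as $e^{f-c}$ over the germ $(Y,N)$.

\section{Canonical transformations of families}

Fix $n$. Write $\sD=\sD^n$, and let $\sV=\sD^{2n}$ have coordinates $(t,p)$ and the form $\lambda=p\,dt$. Differentials in this section are relative to a base germ $\sT$. Put
$$
\cF=\cV(\sT\times\sD)\,,\qquad \Fam(\sT)=\Mod_\cF\,.
$$
Objects of $\Fam$ are families of categories with formal parameters $t$. \emph{Kernels} are modules over $\cF\otimes_{\cV(\sT)}\cF=\cV(\sT\times\sD\times\sD)$. They compose, and act on $\Fam$, by the convolution $*=\otimes_\cF$.

\subsection{Phases}
\begin{definition}
An \emph{exact Lagrangian} over $\sT$ is a smooth family of Lagrangian germs $C\subset\sT\times\sV$ containing $Z\times0$, with a function $h\in J(C)$ such that $dh=\lambda|_C$. A \emph{phase} is a function $W(t,v)\in J(\sT\times\sD\times\sD^N)$ such that the $\partial W/\partial v_j$ have independent differentials. It \emph{generates} the exact Lagrangian
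$$
C=\{(t,\partial_tW):\partial_vW=0\}\,,\qquad h=W|_C\,.
$$
We write $\Int e^W\in\Fam(\sT)$ for $e^W$ with scalars restricted to $\cF$.
\end{definition}

Let $G(\sT)$ be the group of symplectic automorphisms of $\sT\times\sV$ over $\sT$. They fix $Z\times0$ but may move $T\times0$. The pairs $(g,h)$ with $h\in J(\sT\times\sV)$ and $g^*\lambda-\lambda=dh$ form a central extension
$$
0\to J\to\widetilde G\to G\to1\,.
$$
Indeed, the primitive of $g^*\lambda-\lambda$ that vanishes on $T\times0$ lies in $J$.

The group $\widetilde G$ acts on exact Lagrangians. The graph of $(g,h)$ is an exact Lagrangian for the form $p'dt'-p\,dt$, and its phases $W_g(t',t,v)$ give kernels. As usual \cite{Ho}, if $W$ generates $C$, then $W_g+W$ is a phase generating $gC$, with $t$ counted among the auxiliary variables. Proposition \ref{exp} and (V3) give
\begin{equation}\label{fubini}
\Int e^{W_g}*\Int e^W\simeq\Int e^{W_g+W}\,.
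\end{equation}
The same holds for the composition of two kernels.

\begin{proposition}\label{delta}
The kernel $\Int e^{v\cdot(t'-t)}$ is the unit for convolution. Also $\Int e^{v_1v_2}\simeq\cF$.
\end{proposition}

\begin{proof}
This is Kn\"orrer periodicity. Take $E=\cO[u^{\pm1}][\eta_1,\ldots,\eta_n]$ with $|\eta_i|=-1$ and
$$
\delta=\sum_i(t_i'-t_i)\,\partial/\partial\eta_i+uv_i\eta_i\,.
$$
It is full, and $\sEnd E$ is the Koszul complex of the regular sequence $(t'-t,v)$. In particular, all $\sEnd E$-modules are $v$-torsion. Multiplication by the $\eta_i$ defines a map of dg algebras over $\cO_{\sT\times\sD\times\sD}[u^{\pm1}]$ from the Koszul resolution of the diagonal to $\sEnd E$. It is a quasi-isomorphism. The second statement is the same computation.
\end{proof}

\begin{proposition}\label{stat}
Let $(C,h)$ be an exact Lagrangian.
\begin{enumerate}
\item[(a)] Locally it is generated by a phase, with $N$ of either parity.
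\item[(b)] If $W$ and $W'$ generate it and $N\equiv N'$ mod $2$, then $\Int e^W$ and $\Int e^{W'}$ are locally equivalent. Every autoequivalence of $\Int e^W$ in $\Fam$ is locally the identity or the shift.
\item[(c)] Multiplication by functions of $(t,v)$ induces an isomorphism
$$
\hO_C[u^{\pm1}]\longrightarrow H^\bullet\sEnd\big(\mathrm{id}_{\int e^W}\big)\,,
$$
which every equivalence in \textup{(b)} respects.
\item[(d)] Under \textup{(c)}, convolution with $\Int e^{W_g}$ acts by transport along $g:C\to gC$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near a point of $Z$, choose a constant symmetric matrix $Q$ such that $t'=-p-Qt$ are relative coordinates on $C$. Put $\Phi(t',t)=t'\cdot t+\frac12t\cdot Qt$ and $S(t')=(h+\Phi)|_C$. Then $dS=t\,dt'$, so $S(v)-\Phi(v,t)$ generates $(C,h)$. Adding the square of a new variable changes the parity. This proves (a).

The kernel $e^\Phi$ is invertible, with inverse the transpose of $e^{-\Phi}$. Indeed, by \eqref{fubini} and a linear change of the auxiliary variables, both composites are the kernel of Proposition \ref{delta}. The function $\Phi+W$ has nondegenerate Hessian in $(t,v)$ and critical value $S(t')$. By the Morse lemma with parameters, it is locally $S(t')+\sum_{j=1}^{n+N}w_j^2$. Hence
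\begin{equation}\label{morse}
e^\Phi*\Int e^W\simeq e^S\otimes_\cF\Int e^{\sum w_j^2}\,.
\end{equation}
By Proposition \ref{delta}, the last factor depends only on the parity of $N$, and its square is $\cF$. So \eqref{morse} is an invertible $\cF$-module, and its category of endofunctors is $\cF$. Proposition \ref{pic} now gives (b).

Multiplication by $w_j$ is zero in the cohomology of $\sEnd(\mathrm{id})$. It suffices to check this when the base $\sT\times\sD$ is replaced by a point. There it is a scalar, and it acts nilpotently on a factorization. Therefore functions of $(t',t,v)$ act on \eqref{morse} through their restriction to the critical set $\{w=0\}=C$. Functions on $C$ are functions of $t'$, which act through the $\cF$-linear structure. The endomorphisms of the unit of $\cF$ are $\hO_{\sT\times\sD}[u^{\pm1}]$. Since \eqref{fubini} commutes with multiplication by functions of $(t,v)$, this proves (c). The same compatibility proves (d).
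\end{proof}

Note that in (c) the function $up_i$ acts as $\partial(uW)/\partial t_i$. This is the class $m_{(i)}$ of Sec.~2.1.

\subsection{The group of kernels}
Let $\cG(\sT)$ be the space of pairs consisting of an element $(g,h)\in\widetilde G(\sT)$ and a kernel that is locally equivalent to $\Int e^{W_g}$, where $W_g$ is a phase of $(g,h)$ with $N\equiv n$ mod $2$. The local equivalence is a condition, and is not part of the data.

Apply Proposition \ref{stat} with $2n$ variables. Together with \eqref{fubini} and Proposition \ref{delta}, it shows that $\cG$ is a sheaf of groups under convolution, and that $\pi_0\cG=\widetilde G$. It acts on $\Fam$.

Convolution is linear over $\Mod_{\cV(\sT)}$, and $e^c\otimes\Int e^W\simeq\Int e^{W+c}$ for $c\in J(\sT)$. So $\cG$ is an algebra in sheaves with an action of $J$, and $\cG/J$ is again a group. Put $\cE=B(\cG/J)$. Since $J$ acts freely on $\pi_0\cG$,
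\begin{equation}\label{square}
B\cG=\cE\times_{BG}B\widetilde G\,.
\end{equation}
Let $q:\sV/G\to BG$ be the projection. By Proposition \ref{stat}(b)--(d), the fibration $\cE\to BG$ has the relative homotopy sheaves
\begin{equation}\label{homotopy}
\pi_2=q_*\Z/2\,,\qquad\pi_3=q_*\hO^\times\,,\qquad\pi_{2k+3}=q_*\hO\,u^{-k}\quad(k\geq1)\,,
\end{equation}
and no others. The functor $q_*$ is exact, because $\sT\times\sV$ and $\sT$ have the same underlying space. Thus cohomology with these coefficients can be computed on $\sV/G$.

The \emph{dilations} $(t,p,h,u)\mapsto(at,ap,a^2h,a^{-2}u)$, with $a\in\cO^\times(\sT)$, act on all the data above. Hence the fibration is $\C^\times$-equivariant.

We need three subgroups of $G$.
\begin{itemize}
\item $F$ preserves the fibration $(t,p)\mapsto t$.
\item $P$ preserves the zero section $\sD=\{p=0\}$. We lift it to $\widetilde G$ by requiring $h|_\sD=0$.
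\item $P_0\subset P$ also preserves the vertical subbundle along $\sD$.
\end{itemize}
Each of them acts on $\sD$. Choosing a square root of the Jacobian defines double covers $F'$, $P'$, $P_0'$. They contain $ML_n=\{(A,z):z^2=\det A\}$.

The preimage of $F$ in $\widetilde G$ consists of pairs $(f,\varphi)$, where $f\in J(\sT\times\sD)$ and $\varphi$ is an automorphism of $\sT\times\sD$ over $\sT$. It acts on $\Fam$ by tensoring with $e^f$ and transporting along $\varphi$. This action is coherent by Proposition \ref{exp}, and its kernels have the phases $f(t)+v\cdot(t'-\varphi(t))$. It defines the \emph{tautological section} $\sigma_F$ of $\cE$ over $BF$.

\subsection{Weights}
Consider a sheaf of groups $K=U\rtimes H$, where $H$ is a connected complex reductive group with a cocharacter $\gamma$. Suppose that $U$, as a sheaf of pointed sets, consists of the vector-valued germs $\phi(z)$ on $\sT\times\sD^r$ whose Taylor series in $z$ involve only prescribed monomials. Suppose that $\gamma(a)$ acts on each component by
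$$
\phi\mapsto a^{-\beta}\phi(a^{\alpha_1}z_1,\ldots,a^{\alpha_r}z_r)\,,\qquad\alpha_i>0\,,
$$
and that every prescribed monomial has weight at least $d>0$.

\begin{proposition}\label{weights}
Let $\chi$ be a character of $H$ of weight $w$ under $\gamma$. Then
$$
H^i(BK,\hO_\chi)=0\quad\text{for } i>|w|/d\,.
$$
Moreover, $BH\to BK$ induces an isomorphism on cohomology with constant coefficients, and $H^i(BK,\hO^\times)=H^{i+1}(BH,\Z)$ for $i\geq1$.
\end{proposition}

\begin{proof}
The map $BU\to BK$ is an $H$-torsor, and $H$ is Stein. Averaging over a maximal compact subgroup shows that $H^i(BK,\hO_\chi)$ embeds in $H^i(BU,\hO)$. Let $e_l$ be the operator that pulls a class back along the action of $\gamma(a)$ and takes the coefficient of $a^l$. The image of the embedding is fixed by $e_l$ for $l=w$ or $l=-w$.

The operator $e_l$ acts on the spectral sequence of the bar construction, whose term $E_1^{jm}$ is the normalized part of $H^m(U^j,\hO)$. It suffices to show that $e_l=0$ on $E_1^{jm}$ for $j+m>|l|/d$. The action on $U^j$ extends holomorphically to $a=0$, so we may assume $l\geq0$.

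Split $\phi=\phi_{\leq l}+\phi_{>l}$ according to weight. The action of $\gamma(a)$ is obtained from the holomorphic map
$$
(a,b,\phi)\longmapsto\gamma(a)\phi_{\leq l}+b\,a^{-l-1}\gamma(a)\phi_{>l}
$$
by setting $b=a^{l+1}$. Setting $b=0$ instead does not change the coefficient of $a^l$. Thus $e_l$ factors through restriction to the finite-dimensional vector space $(U_{\leq l})^j$. This space has no cohomology for $m>0$. For $m=0$, a normalized function vanishes when any of its $j$ arguments is zero, so all its terms have weight at least $jd$. This proves the first statement.

Scalar multiplication contracts $U$, which gives the second. The third follows from the exponential sequence and the case $w=0$.
\end{proof}

The groups $G$ and $F'$ act transitively on $\sV$, and $P'$ and $P_0'$ act transitively on $\sD$. After adjoining dilations, the stabilizer of the origin has the form $U\rtimes H$. Here $H=Sp_{2n}\times\C^\times$ for $G$, and $H=ML_n\times\C^\times$ in the other cases. Without the double covers, $GL_n$ replaces $ML_n$.

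Elements of $U$ correspond bijectively to generating functions $t\cdot p+\phi(t,p)$, where $p$ now denotes the new momentum. The scaling $(a^\alpha t,a^\beta p)$ gives $t^ip^j$ the weight $\alpha(i-1)+\beta(j-1)$, and gives $u$ the weight $\pm(\alpha+\beta)$. Its fourth power lifts to $H$. Proposition \ref{weights} yields the following table.
\begin{equation}\label{table}
\begin{array}{c|l|c|c}
&\text{monomials in }\phi&(\alpha,\beta)&H^r(BK,\hO\,u^{-k})=0\text{ for}\\ \hline
G&t^ip^j\ (i+j\geq3)&(1,1)&r>2k\\
F'&t^i,\ t^ip\ (i\geq2)&(1,-1)&r>0\\
P'&t^ip\ (i\geq2),\ t^ip^j\ (j\geq2)&(1,2)&r>3k\\
P_0'&t^ip\ (i\geq2),\ t^ip^j\ (j\geq3)&(1,1)&r>2k
\end{array}
\end{equation}
In the second row $\phi$ is regarded as a vector-valued function of $t$ alone.

\subsection{The coherent action}
\begin{theorem}\label{weil}
The fibration $\cE\to BG$ has a pointed, dilation-equivariant section. The homotopy classes of such sections form a torsor under $H^4(BSp_{2n},\Z)=\Z c_2$. Each section defines a coherent action of $\widetilde G$ on $\Fam$ in which $(g,h)$ acts locally by the kernel $\Int e^{W_g}$.
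\end{theorem}

\begin{proof}
Divide by dilations and work relative to the base point, which becomes $B\C^\times$. It is a retract, so relative cohomology is a direct summand of absolute cohomology. We climb the Postnikov tower. At the stage $\pi_j$ the obstruction lies in $H^{j+1}(\pi_j)$, and two lifts differ by an element of $H^j(\pi_j)$. These groups are given by \eqref{homotopy}, Proposition \ref{weights} and \eqref{table}.

For $j=2$ they vanish, as does $H^1(\pi_2)$, since $BSp_{2n}$ is $3$-connected. For $j=3$ the obstruction lies in $H^5(BSp_{2n}\times B\C^\times,\Z)=0$, and the lifts form a torsor under $H^4(BSp_{2n},\Z)$. For $j=2k+3$ with $k\geq1$, the cohomology of $\pi_j$ vanishes in all degrees $\geq j-2$. So these stages change neither $\pi_0$ nor $\pi_1$ of the space of sections, and we may pass to the limit.

By \eqref{square}, a section gives a homomorphism $\widetilde G\to\cG$.
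\end{proof}

Fix one such section $\sigma$ for each $n$. It need not agree with $\sigma_F$, and orientations serve to correct this. Let $\cB$ be the fiber of the map $c_2:BG\to K(\Z/2,4)$. On $BML_n$ we have $c_1=2\ell$, and the class $c_2$ of $Sp_{2n}$ restricts to $2\tau$, where $\tau=c_2-2\ell^2$. Also $H^3(BML_n,\Z/2)=0$. Hence $BF'$ and $BP'$ lift to $\cB$, uniquely up to homotopy.

\begin{proposition}\label{level}
For $n\geq2$ there is, up to homotopy, exactly one pointed equivariant section $\sigma_0$ of $\cE$ over $\cB$ whose pullback to $BF'$ is homotopic to $\sigma_F$.
\end{proposition}

\begin{proof}
The fiber $K(\Z/2,3)$ of $\cB\to BG$ does not affect cohomology with coefficients in complex vector spaces. It replaces $BSp_{2n}$ by a $3$-connected space whose $H^4$ is generated by $c_2/2$. As in Theorem \ref{weil}, the sections over $\cB$ form a torsor under $\Z\cdot c_2/2$. This generator restricts to $\tau$.

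Compare $\sigma$ with $\sigma_F$. The first difference lies in $H^2(BGL_n,\Z/2)$, which is generated by $c_1$, so it vanishes on $BF'$. The second difference is then a class
$$
\varepsilon\in H^4(BML_n\times B\C^\times,B\C^\times;\Z)\,.
$$
It is well defined, since $H^1$ with coefficients in $\Z/2$ vanishes. By \eqref{table} there are no further differences.

Let $\mathbb T\subset GL_n$ be the diagonal torus, and map it to $ML_n$ by a lift of the squaring map. The group containing $\varepsilon$ is torsion free, so $\varepsilon$ is determined by its pullback to $B\mathbb T\times B\C^\times$. We claim that this pullback is invariant under the Weyl group of $Sp_{2n}$. The section $\sigma$ is invariant, being defined on $BSp_{2n}$. A signed permutation has a phase made of terms $t'_jt_i$, terms $v_i(t'_j-t_i)$, and possibly one square $v_0^2$ to fix the parity. The product of this phase with $u$ is strictly invariant under $\mathbb T\times\C^\times$, acting on $t'$ through the signed permutation and with suitable weights on $v$. So its kernel is equivariant, and identifies $\sigma_F$ with its conjugate. This proves the claim.

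Thus $\varepsilon$ is a rational multiple of the sum of the squares of the Chern roots, that is, $\varepsilon=\kappa\tau$. Restriction to $SL_n$ shows that $\kappa\in\Z$. Shifting $\sigma$ by $-\kappa c_2/2$ gives $\sigma_0$, and no other shift does.
\end{proof}

For $n=1$ we let $\sigma_0$ be the pullback of $\sigma$.

\section{The Rozansky--Witten 2-category}

\subsection{Frames}
Let $(X,\omega)$ be holomorphic symplectic of dimension $2n$. A point $x\in X_\dR(\sT)$ defines the germ $\mathsf X_x=(T\times X,\mathrm{graph}\,x)$. A \emph{frame} is a symplectic isomorphism $\psi:\sT\times\sV\to\mathsf X_x$ over $\sT$. Frames exist locally: extend $x$ to $T$ and translate a Darboux chart. They form a $G$-torsor, which gives a map $X_\dR\to BG$. The associated bundle with fiber $\sV$ is $X\to X_\dR$.

Call $x$ \emph{isotropic} if, locally on $\mathsf X_x$, the pullback of $\omega$ equals $d\theta$ for a $1$-form $\theta$ on $T\times X$ that vanishes at every point of the graph. Here $d$ is the absolute differential. Isotropic points form a subsheaf $X^\iso\subset X_\dR$. It contains $L_\dR$ for every Lagrangian $L$: take $\theta=p\,dt$ in a chart where $L=\{p=0\}$.

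Two such primitives differ by $dc$ for a unique $c\in J(\mathsf X_x)$, because a function whose differential vanishes on an analytic set is locally constant on it. Consider triples $(\psi,\theta,h)$, where $h\in J(\sT\times\sV)$ is a relative primitive of $\psi^*\theta-\lambda$. Identify $(\psi,\theta,h)$ with $(\psi,\theta+dc,h+\psi^*c)$. The result is a $\widetilde G$-torsor, that is, a lift $X^\iso\to B\widetilde G$.

By \eqref{square}, any lift of $X_\dR\to BG$ to $\cE$ now defines a $\cG$-torsor on $X^\iso$. The section $\sigma$ provides such a lift for every $X$. An orientation is a lift $X_\dR\to\cB$, so $\sigma_0$ provides another for oriented $X$. Twisting $\Fam$ by the torsor gives a sheaf of $\infty$-categories $\Fam_X$ on $X^\iso$, tensored over $\Mod_\cV$.

\subsection{Branes}
Let $L\subset X$ be a closed Lagrangian submanifold and $x\in L_\dR(\sT)$. Put $C=(T\times L,\mathrm{graph}\,x)$. The form $\theta|_C$ is closed, and has a unique absolute primitive in $J(C)$. In any frame this gives an exact Lagrangian, compatibly with the action of $\widetilde G$.

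\begin{definition}
A \emph{brane} on $L$ is a section of $\Fam_X$ over $L_\dR$ that, in a frame, is locally equivalent to $\Int e^W$, where $W$ generates this exact Lagrangian and $N$ is even.
\end{definition}

The condition does not depend on the frame, by \eqref{fubini}. By Proposition \ref{stat}, branes are the sections of a fibration $\cQ_L\to L_\dR$ with connected fibers. Its homotopy sheaves are the direct images from $L$ of
\begin{equation}\label{branes}
\pi_1=\Z/2\,,\qquad\pi_2=\hO^\times\,,\qquad\pi_{2k+2}=\hO\,u^{-k}\quad(k\geq1)\,.
\end{equation}
On the manifold $L$ we have $\hO=\cO_L$. So a brane exists and is unique up to equivalence if $L$ is a polydisc. This will give part (1) of Theorem \ref{main}.

For any $x\in X^\iso(\sT)$, the preimage of $L_\dR$ is the germ $(T,x^{-1}L)$. By (V2), a brane extends by zero to a section $\cL$ of $\Fam_X$ on all of $X^\iso$. By \eqref{morse}, each $\cL_x$ is locally the extension by zero of an invertible $\cF$-module, in a suitable frame. It is therefore dualizable, and the $\cV(\sT)$-linear categories $\sHom(\cL_x,\cM_x)$ commute with base change. The category
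\begin{equation}\label{hom}
\mathrm{Hom}(\cL,\cM)=\varprojlim_{x:\,\sT\to X^\iso}\sHom(\cL_x,\cM_x)
\end{equation}
then represents the functor $\mathcal C\mapsto\mathrm{Map}(\mathcal C\otimes_\Lambda\cL,\cM)$ on $\Lambda$-linear categories. In an $\infty$-category tensored over a monoidal one, objects with representable morphism objects span an enriched $\infty$-category \cite{Hi,He}.

For open $O\subset X$, we define $\RW_X(O)$ as the enriched category spanned by the branes in $\Gamma(O^\iso,\Fam_X)$, with $\Fam_X$ built from $\sigma$. Using $\sigma_0$ we get $\RW^0_X$. A brane determines its support, and being a brane is a local condition. So both are sheaves. They are natural by construction.

\subsection{The local form}
Let $X=T^*Y$. Frames that respect the cotangent fibers give a map $X_\dR\to BF$, and so $\sigma_F$ gives a third lift to $\cE$.

\begin{proposition}\label{cot}
For the lift $\sigma_F$, every function $W$ on $Y$ defines a brane $\cL_W$ on the graph of $dW$, and $\sHom(\cL_W,\cL_{W'})\simeq\MF(Y,W'-W)$. Composition is the tensor product.
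\end{proposition}

\begin{proof}
Let $x\in X^\iso(\sT)$ project to $y\in Y_\dR(\sT)$, and put $\mathsf Y_y=(T\times Y,\mathrm{graph}\,y)$. The exact Lagrangians in $\mathsf X_x$ that project isomorphically onto $\mathsf Y_y$ form a torsor under $J(\mathsf Y_y)$. By the definition of $\sigma_F$, the value of $\Fam_X$ at $x$ is $\Mod_{\cV(\mathsf Y_y)}$, twisted by this torsor through the exponential. Thus each point of the torsor defines an object. If two points differ by $f$, the category of morphisms between their objects is $e^f$. Composition is $e^f\otimes e^{f'}\to e^{f+f'}$.

When $x$ lies on the graph of $dW$, the graph supplies such a point. This defines $\cL_W$. Let $N$ be the critical set of $W'-W$. For $x\in N_\dR(\sT)$, take $\theta$ to be the Liouville form minus $dW$. One sees that the two points differ by the pullback of $f=W'-W-c$, where $c$ is the critical value.

For general $x$, the category $\sHom(\cL_{W,x},\cL_{W',x})$ equals its value on $(T,x^{-1}N)$. So the limit \eqref{hom} may be taken over $N_\dR$. There $\mathsf Y_y=\sT\times_{N_\dR}(Y,N)$, and the colimit of these presheaves over all $\sT\to N_\dR$ is the germ $(Y,N)$. Hence the limit is $e^f$ over $(Y,N)$, which is $\MF(Y,W'-W)$. Composition restricts both factors to the germ along the triple intersection, multiplies them, and extends by zero. On factorizations this is the usual tensor product, which is already supported on the triple intersection.
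\end{proof}

\begin{proof}[Proof of parts \textup{(2)} and \textup{(4)} of Theorem \ref{main}]
Choose a Darboux polydisc $O\subset T^*Y$ whose fibers are transverse to the given Lagrangians. Shrink the polydisc $Y$ so that they are graphs over it. By \eqref{homotopy}, two lifts of $O_\dR$ to $\cE$ differ by classes in
\begin{equation}\label{diff}
H^2(O,\Z/2)\,,\qquad H^3(O,\cO^\times)\,,\qquad H^{2k+3}(O,\cO)\,.
\end{equation}
These sheaves have no higher cohomology on $O$, so our lift is homotopic to $\sigma_F$. By part (1), the given branes become the $\cL_{W_i}$. Now apply Proposition \ref{cot}.

It remains to describe finite rank intrinsically. Locally $\MF(Y,f)$ is the category of all sheaves of modules over $A=\sEnd E$. The torsion condition is automatic, as the derivatives of $f$ annihilate the cohomology of $A$. Call an object $M$ \emph{finite} if $\sHom(M,-)$, with values in sheaves of $\Lambda$-modules, preserves colimits and commutes with tensoring by such sheaves. This notion depends only on the sheaf of categories. Factorizations and their local summands are finite. Conversely, if $M$ is finite, then $\sHom(M,A)\otimes_AM\simeq\sEnd M$. The germ of the identity at any point then factors through a perfect $A$-module, so $M$ is locally a summand of a factorization. Such objects include the units and are closed under tensor products. This proves (2).

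For $n\geq2$, part (4) follows from Propositions \ref{level} and \ref{cot}. For $n=1$, use \eqref{diff} with $O=T^*Y$. The first difference is a multiple of $c_1(Y)$ mod $2$, hence zero, and the other groups vanish.
\end{proof}

\subsection{Global branes}
Frames that take $\sD$ to $L$ define a map $L_\dR\to BP$. The fibration $\cQ_L$ is pulled back from a universal one, whose fiber is the space of families locally equivalent to $\cF$. For $\sigma$ it lives on $BP$, and for $\sigma_0$ on $BP\times_{BG}\cB$. It is equivariant under dilations.

\begin{proof}[Proof of part \textup{(3)} of Theorem \ref{main}]
On either base, the first obstruction lies in $H^2(BGL_n,\Z/2)=\{0,c_1\}$. We show that it is nonzero. Over $\mathbb P^1$, with a constant frame, take the Lagrangians $p_1=st_1$, $p_2=\cdots=p_n=0$. They have the even phases
$$
\frac s2\,t_1^2\quad(s\neq\infty)\,,\qquad\qquad t_1v-\frac{v^2}{2s}+\frac{w^2}2\quad(s\neq0)\,.
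$$
On the overlap, after translating $v$, the second is the first plus $\frac12(w^2-v^2/s)$. The two local trivializations of the category of this quadratic form come from the two orderings of its factors $w\pm v/\sqrt s$. They differ by the shift, and the monodromy around $s=0$ exchanges them. So the obstruction in $H^2(\mathbb P^1,\Z/2)$ is nonzero, and the universal one is $c_1$.
\end{proof}

\begin{proof}[Proof of part \textup{(5)} of Theorem \ref{main}]
If $n=1$, then by \eqref{branes} the class $c_1(L)$ mod $2$ is the only obstruction. Let $n\geq2$. A spin structure gives a map $L_\dR\to BP'$ compatible with the lifts to $\cB$. So we may work with the universal fibration over $BP'$, divided by dilations.

Over $BH$, with $H=ML_n\times\C^\times$, it has a section. Indeed, $\sigma_0$ is tautological there by Proposition \ref{level}, and the tautological action fixes $\cF$. By Proposition \ref{weights}, restriction to $BH$ is injective on $H^2(\pi_1)$ and $H^3(\pi_2)$. The lift through the first stage is unique on both bases, since $H^1(BH,\Z/2)=0$. Hence the first two obstructions vanish.

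The remaining ones lie in $H^{2k+3}(BK,\hO\,u^{-k})$. By \eqref{table}, these groups vanish when $2k+3>3k$, that is, for $k=1,2$. Pull the resulting partial section back to $L_\dR$. The obstructions to continuing it lie in $H^{2k+3}(L,\cO_L)$ with $k\geq3$. This proves the cohomological criterion.

Now suppose that $TL$ has a holomorphic complement in $TX|_L$. Its symplectic orthogonal is another complement, and the midpoint of the two is a Lagrangian complement. Locally it can be made vertical by a transformation with generating function $t\cdot p+\frac12p\cdot Q(t)p$. The frames in which it is vertical give a map $L_\dR\to BP_0'$. Over $BP_0'$ the first two obstructions vanish as before. All the others vanish by \eqref{table}, since $2k+3>2k$.
\end{proof}

\begin{remark}
The loss from $2k$ to $3k$ in \eqref{table} is caused by the monomials $p_ip_j$, which have weight zero under dilations. They record the extension class of $TL\subset TX|_L$. We expect the remaining obstructions to be removable for every spin Lagrangian, but the weight count alone does not show it.
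\end{remark}

\subsection{Example}
Let $X$ be a K3 surface. Every smooth connected compact curve $L\subset X$ is Lagrangian, and its canonical bundle has even degree. The groups $H^j(L,\cO^\times)$ and $H^j(L,\cO)$ vanish for $j\geq2$. By \eqref{branes}, the equivalence classes of branes on $L$ form a torsor under $H^1(L,\Z/2)$. Thus a curve of genus $g$ carries exactly $2^{2g}$ branes, as many as it has theta characteristics.

Let two distinct curves meet at the points $x_a$ with multiplicities $r_a$. Near $x_a$ the difference of their generating functions is $t^{r_a+1}$ in a suitable coordinate. For any branes on them we obtain
$$
\mathrm{Hom}(\cL,\cL')\simeq\prod_a\MF(\C,t^{r_a+1})\,.
$$
The finite objects of the $a$-th factor are sums of the $r_a$ indecomposable factorizations $t^j\cdot t^{r_a+1-j}$, $1\leq j\leq r_a$. For three distinct curves, composition is zero unless they have a common point, and at such a point it is the tensor product of factorizations. Theorem \ref{main} assembles these local rules, together with the monoidal categories $\mathrm{Hom}(\cL,\cL)$, into one coherently associative 2-category.

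\end{document}
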